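\documentclass[10pt]{amsart}
\usepackage{amsfonts,amssymb,amsthm,amsmath,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\cyl}{\mathrm{cyl}}

\begin{document}
\title[Individual Lyapunov exponents: uniform upper bounds]{Individual Lyapunov exponents of Teichm\"uller curves: Upper bounds uniform in the genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound each Lyapunov exponent of the Hodge bundle after the first away from $1$, in terms of its relative position in the spectrum alone. Every Teichm\"uller curve in genus $g$, and more generally every ergodic $SL_2(\R)$-invariant probability measure, satisfies $1-\lambda_{k+1}\geq c\,(k/g)^4/\log^2(2g/k)$ with an absolute constant $c>0$. In the minimal strata the power $4$ improves to $2$. We also construct Teichm\"uller curves with $1-\lambda_{k+1}\leq C(k/g)^2$. As an application, $\lambda_k$ can tend to $1$ in large genus if and only if $k=o(g)$.
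\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
For $g\geq 2$, write $\Omega\mathcal{M}_g(m_1,\dots,m_n)$ for the stratum of holomorphic one-forms in genus $g$ whose zeros have orders $m_1,\dots,m_n$. By an \emph{invariant measure} we mean an ergodic $SL_2(\R)$-invariant probability measure on the area one locus of a stratum. Each Teichm\"uller curve carries one, and so does each connected component of a stratum. The non-negative Lyapunov exponents of the Hodge bundle for such a measure are
$$1=\lambda_1\geq\lambda_2\geq\dots\geq\lambda_g\geq 0 .$$

Their sum can be computed \cite{KZ97,Fo02,EKZ14}, but little is known about a single exponent. Yu and Zuo \cite{YZ12} bounded the normalized Harder--Narasimhan slopes $w_i$ of the Hodge bundle on a Teichm\"uller curve and deduced $\sum\lambda_i\leq (g+1)/2$. This says nothing about $\lambda_k$ for $k\leq g/2$. To bound individual exponents they had to assume that each nonzero one is the normalized degree of a line bundle summand of the Hodge bundle. Their bound then reads $1-\lambda_{k+1}\geq 2k/(2g-1)$ in $\Omega\mathcal{M}_g(2g-2)$ and $\lambda_2\leq 1/2$ in $\Omega\mathcal{M}_g(1^{2g-2})$.

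Without that assumption the slopes give \emph{lower} bounds for $\lambda_1+\dots+\lambda_k$. This was conjectured by Yu \cite{Yu} and proved by Eskin, Kontsevich, M\"oller and Zorich \cite{EKMZ}. In the other direction, Forni \cite{Fo02} proved $\lambda_2<1$, and Athreya and Forni \cite{AF} obtained a gap which is uniform on each stratum. Both rest on recurrence to compact sets and give no estimate in terms of the genus. Partial sums are also bounded above by averages of the Higgs field, see \cite{Fo02,YZh}, but these averages are hard to estimate. None of these results prevents a fixed proportion of the spectrum from tending to $1$ as $g$ grows.

Our main result makes no assumption on the Hodge bundle, and the bound depends only on $k/g$.

\begin{theorem}[Theorem \ref{main}]\label{intro}
There is an absolute constant $c>0$ such that every invariant measure on every stratum $\Omega\mathcal{M}_g(m_1,\dots,m_n)$ satisfies, for $1\leq k\leq g-1$,
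$$\lambda_{k+1}\leq 1-c\,\frac{(k/g)^4}{\log^2(2g/k)} .$$
If $n-1\leq ck$, in particular for every $k$ in $\Omega\mathcal{M}_g(2g-2)$, then
$$\lambda_{k+1}\leq 1-c\,\frac{(k/g)^2}{\log^4(2g/k)} .$$
\end{theorem}

\begin{corollary}[Corollary \ref{count}]
For every invariant measure in genus $g$ and every $0<\delta\leq 1/2$, at most $Cg\,\delta^{1/4}\log^{1/2}(1/\delta)$ of the exponents $\lambda_2,\dots,\lambda_g$ lie in $[1-\delta,1]$. The constant $C$ is absolute.
\end{corollary}

The bound of Yu and Zuo itself does not survive the removal of their assumption, even up to a constant factor in $1-\lambda_{k+1}$.

\begin{theorem}[Theorem \ref{example}]
There is a constant $C$ such that, for every odd $g\geq3$, some Teichm\"uller curve in $\Omega\mathcal{M}_g(1^{2g-2})$ has $\lambda_{k+1}\geq 1-C(k/g)^2$ for all $1\leq k\leq g-1$.
\end{theorem}

So the best power of $k/g$ in the first bound of Theorem \ref{intro} lies between $2$ and $4$. We have not been able to determine it, and we do not claim that the second bound is optimal. The threshold $k=o(g)$ is exact, however. Kontsevich and Zorich conjectured that $\lambda_2\to1$ on the hyperelliptic components, and \cite{EKMZ} proves that $\lambda_k\to1$ there for each fixed $k$. We find where this stops.

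\begin{corollary}[Corollary \ref{hyp}]
On the hyperelliptic components of strata, $\lambda_{k(g)}\to1$ as $g\to\infty$ if and only if $k(g)/g\to0$.
\end{corollary}

The proof averages a logarithmic volume over circles in Teichm\"uller discs, as Kontsevich and Forni did for the sum \cite{KZ97,Fo02}. We replace the Hodge norm by the Sobolev norm of order $-1/2$ on functions. Its square turns out to be superharmonic on every Teichm\"uller disc. The defect from being harmonic can be estimated from below, outside a small number of dimensions, by a Hardy-type inequality near the zeros. That inequality is then proved for a typical surface, with constants which do not depend on the measure.

The flat Cauchy--Riemann operators and the identity \eqref{energy} were brought into this subject by Forni \cite{Fo97}, who also studied the Teichm\"uller flow on negative Sobolev spaces \cite{Fo02}. Variations of the flat Laplacian, of its resolvent and of its determinant appear in \cite{KK,EKZ14}. We use the Voronoi and Delaunay decompositions of Masur and Smillie \cite{MS}, and Veech's scaling argument for counting cylinders \cite{Ve}.

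Throughout, $c$ and $C$ are positive absolute constants which may change from line to line.

\section{The Laplacian on a Teichm\"uller disc}
Let $X$ be a translation surface of area one, with one-form $\omega$ and set of zeros $\Sigma$. Let $r(y)$ be the distance from $y$ to $\Sigma$. Norms and scalar products are those of the complex space $L^2(X)$, and $L^2_0$ is the subspace of functions of mean zero. The Sobolev space $W=W^{1,2}(X)$ embeds compactly in $L^2$, and $C_c^\infty(X\setminus\Sigma)$ is dense in it because points have zero capacity. Let $\partial,\bar\partial$ be the derivatives in the flat coordinate. Integration by parts and density give
\begin{equation}\label{energy}
\En(u):=\tfrac14\|\nabla u\|^2=\|\partial u\|^2=\|\bar\partial u\|^2\qquad(u\in W).
\end{equation}
We write $\En(u;U)=\frac14\int_U|\nabla u|^2$. Let $D$ be the self-adjoint operator of the form $\En$, and let $R_\tau=(\tau+D)^{-1}$ for $\tau>0$.

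The Teichm\"uller disc of $X$ consists of the surfaces $X_\zeta$, $|\zeta|<1$, given by the forms $(\omega+\zeta\bar\omega)/\sqrt{1-|\zeta|^2}$. They all have the same underlying space, the same area form and the same $W$. Their energies are
$$\En_\zeta(u)=\frac{\|\bar\partial u-\zeta\partial u\|^2}{1-|\zeta|^2}.$$
For a function $\Phi$ on the disc put $\Delta\Phi(X)=\partial_\zeta\partial_{\bar\zeta}\Phi(X_\zeta)|_{\zeta=0}$, and likewise at every other point. This is one quarter of the Laplace--Beltrami operator for the metric of curvature $-4$. For a fixed $f\in L^2_0$ define
\begin{equation}\label{Q}
Q_X(f)=\langle D^{-1/2}f,f\rangle=\frac1\pi\int_0^\infty\langle R_\tau f,f\rangle\frac{d\tau}{\sqrt\tau},\qquad N_X(f)=-\Delta Q(f).
\end{equation}

\begin{lemma}\label{super}
For $\phi\in W$ put $F_\tau(\phi)=\min_{\psi\in W}\big(\|\partial\phi-\bar\partial\psi\|^2+\tau\|\psi\|^2\big)$. The function $Q(f)$ is smooth on the disc, and
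$$N_X(f)\geq\frac1\pi\int_0^\infty F_\tau(R_\tau f)\frac{d\tau}{\sqrt\tau}\geq0 .$$
\end{lemma}
\begin{proof}
Regard $\tau+D_\zeta$ as an isomorphism from $W$ to its antidual, and define $B$ by $\langle Bu,v\rangle=\langle\partial u,\bar\partial v\rangle$. By \eqref{energy},
$$D_\zeta=D-\zeta B-\bar\zeta B^*+2|\zeta|^2D+O(|\zeta|^3).$$
Put $\phi=R_\tau f$. Expanding the inverse to second order, we get
$$-\Delta\langle R_\tau f,f\rangle=\big(\En(\phi)-\langle R_\tau B\phi,B\phi\rangle\big)+\big(\En(\phi)-\langle R_\tau B^*\phi,B^*\phi\rangle\big).$$
The variational formula for the inverse gives
$$\langle R_\tau B\phi,B\phi\rangle=\max_{\psi\in W}\big(2\,\mathrm{Re}\langle\partial\phi,\bar\partial\psi\rangle-\|\bar\partial\psi\|^2-\tau\|\psi\|^2\big)=\En(\phi)-F_\tau(\phi).$$
So the first bracket is $F_\tau(\phi)$. Exchanging $\partial$ and $\bar\partial$ shows that the second is non-negative.

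For $|\zeta|\leq1/2$ the form $\En_\zeta$ is comparable to $\En$, and its derivatives in $\zeta,\bar\zeta$ are bounded by multiples of $\En$. Hence each derivative of $\langle(\tau+D_\zeta)^{-1}f,f\rangle$ is $O(\langle R_\tau f,f\rangle)$ uniformly in $\tau$. We may therefore differentiate under the integral in \eqref{Q}.
\end{proof}

A lower bound for $N_X$ requires control of functions which concentrate near the zeros.

\begin{definition}
Let $q\geq0$ and $\Lambda\geq1$. The surface $X$ has property $H(q,\Lambda)$ if there is an orthogonal projection $\Pi$ of $L^2$, of rank at most $q$, such that
$$\int_{r<s}|u|^2\leq4\|\Pi u\|^2+\varepsilon\|u\|^2+\frac{\Lambda s^2}{\varepsilon}\En(u)$$
for all $u\in W\cap L_0^2$, all $s>0$ and all $0<\varepsilon\leq1$.
\end{definition}

\begin{proposition}\label{defect}
There is an absolute constant $c_1>0$ with the following property. Suppose that $X$ has property $H(q,\Lambda)$ with $q\leq c_1k$. If $f_1,\dots,f_k\in L_0^2$ are orthonormal for the real scalar product defined by $Q_X$, then
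$$\sum_{i=1}^kN_X(f_i)\geq ck\Lambda^{-2}.$$
\end{proposition}
\begin{proof}
Let $Q_X(f)=1$ and put $u_\tau=(R_\tau-R_{2\tau})f$. By the spectral theorem and scaling, for $j=0,1,2$,
\begin{equation}\label{moments}
\int_0^\infty\tau^{1-j}\|D^{j/2}u_\tau\|^2\frac{d\tau}{\sqrt\tau}=\beta_j:=\int_0^\infty\frac{\tau^{5/2-j}\,d\tau}{(1+\tau)^2(1+2\tau)^2}\in(0,\infty).
\end{equation}
Subtracting minimizers gives $F_\tau(u_\tau)\leq2F_\tau(R_\tau f)+2F_{2\tau}(R_{2\tau}f)$. So by Lemma \ref{super},
\begin{equation}\label{Fint}
\int_0^\infty F_\tau(u_\tau)\frac{d\tau}{\sqrt\tau}\leq CN_X(f).
\end{equation}

Fix $0<\varepsilon\leq1$ and $\tau>0$. Put $\delta=\varepsilon^2/\Lambda$, $s=\sqrt{\delta/\tau}$ and $u=u_\tau$. Let $\psi$ be the minimizer for $F_\tau(u)$. For $\eta\in C_c^\infty(X\setminus\Sigma)$ we have $\langle Du,\eta\rangle=\langle\partial u-\bar\partial\psi,\partial\eta\rangle-\langle\psi,\partial^2\eta\rangle$, and thus
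\begin{equation}\label{test}
|\langle Du,\eta\rangle|^2\leq F_\tau(u)\big(\|\partial\eta\|^2+\tau^{-1}\|\partial^2\eta\|^2\big).
\end{equation}
Take for $\eta$ the convolution of $1_{\{r>3s\}}u$ with a standard mollifier of radius $s$. It is defined on $\{r>s\}$ and vanishes on $\{s<r\leq2s\}$, and we extend it by zero. Translation by a vector of length at most $s$ maps $\{r>s\}$ injectively into $X$ and preserves area. So the usual estimates for mollifiers hold:
$$\|\partial\eta\|\leq\frac{C\|u\|}{s},\qquad\|\partial^2\eta\|\leq\frac{C\|u\|}{s^2},\qquad\|u-\eta\|^2\leq C\int_{r<4s}|u|^2+Cs^2\En(u).$$
Write $\En(u)=\langle Du,\eta\rangle+\langle Du,u-\eta\rangle$. Using \eqref{test} for the first term and $H(q,\Lambda)$ for the second, we obtain
$$\En(u)\leq\frac C\delta\,F_\tau(u)^{1/2}\sqrt\tau\,\|u\|+C\frac{\|Du\|}{\sqrt\tau}\Big(\tau\|\Pi u\|^2+\varepsilon\tau\|u\|^2+\varepsilon\En(u)\Big)^{1/2}.$$
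Integrate against $d\tau/\sqrt\tau$. The Cauchy--Schwarz inequality, \eqref{moments} and \eqref{Fint} give
\begin{equation}\label{one}
1\leq C_2\big(\delta^{-2}N_X(f)+T(f)+\varepsilon\big),\qquad T(f)=\int_0^\infty\sqrt\tau\,\|\Pi u_\tau\|^2d\tau,
\end{equation}
with an absolute constant $C_2\geq1$.

Now let $f$ run through the $f_i$. Let $e$ be a unit vector in the range of $\Pi$, and let $e_0$ be its projection to $L_0^2$. The vectors $D^{-1/4}f_i$ are orthonormal over $\R$. Bessel's inequality, applied to real and imaginary parts, gives
$$\sum_i|\langle(R_\tau-R_{2\tau})f_i,e\rangle|^2\leq2\|D^{1/4}(R_\tau-R_{2\tau})e_0\|^2 .$$
The integral of the right side against $\sqrt\tau\,d\tau$ is $2\beta_0\|e_0\|^2$. Hence $\sum_iT(f_i)\leq2\beta_0q$. Choose $\varepsilon=1/(4C_2)$ and $c_1=1/(8\beta_0C_2)$. Summing \eqref{one} over $i$ yields $\sum_iN_X(f_i)\geq k\delta^2/(2C_2)$.
\end{proof}

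\section{Lyapunov exponents}
From now on $\mu$ is an invariant measure and $\EE$ denotes the mean over it. Let $g_t=\mathrm{diag}(e^t,e^{-t})$. The Lyapunov exponents are those of the Gauss--Manin transport along $g_t$, measured in the Hodge norm. Let $H^1_{(0)}\subset H^1(X,\R)$ be the symplectic complement of the plane spanned by $\mathrm{Re}\,\omega$ and $\mathrm{Im}\,\omega$. Its exponents are $\pm\lambda_2,\dots,\pm\lambda_g$.

\begin{theorem}\label{criterion}
Let $1\leq k\leq g-1$ and $q\leq c_1k$. If property $H(q,\Lambda)$ holds on a set $\mathcal G$ with $\mu(\mathcal G)\geq1/2$, then $1-\lambda_{k+1}\geq c\Lambda^{-2}$.
\end{theorem}
\begin{proof}
Choose $X$ according to $\mu$, a uniform angle $\theta$, and a $k$-plane $V\subset H^1_{(0)}$ which is uniform for the Hodge norm of $X$. We extend $\EE$ to all three choices. For $v\in V$ let $a\,dx+b\,dy$ be its harmonic representative on $X$, and put $f_v=a+ib$. Since $v\in H^1_{(0)}$, we have $f_v\in L_0^2$. Choose a basis $v_1,\dots,v_k$ such that the $f_{v_i}$ are orthonormal for $Q_X$. For $Y$ in the Teichm\"uller disc of $X$ let $G(Y)$ be the real Gram matrix of these fixed functions for $Q_Y$, and put $\Phi(Y)=\log\det G(Y)$. Let $Y_t=g_te^{i\theta}X$. It has law $\mu$ for each $t$.

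We first bound $\Phi$ from above. Since $G$ is symmetric and positive, $\Delta\log\det G\leq\mathrm{tr}(G^{-1}\Delta G)$. The right side is minus the sum of $N_Y$ over a $Q_Y$-orthonormal basis of $\{f_v:v\in V\}$. By Lemma \ref{super} and Proposition \ref{defect}, $\Delta\Phi\leq0$ everywhere and $\Delta\Phi(Y_t)\leq-ck\Lambda^{-2}$ when $Y_t\in\mathcal G$. Green's formula in polar coordinates gives
\begin{equation}\label{green}
\EE\,\Phi(Y_t)=\int_0^t\frac4{\sinh2s}\int_0^s\EE\,\Delta\Phi(Y_\sigma)\sinh2\sigma\,d\sigma\,ds\leq-ck\Lambda^{-2}\log\cosh t .
\end{equation}

Next we bound $\Phi$ from below. There is a function $K\geq1$, bounded on compact subsets of the stratum, with the following property. Every real class of Hodge norm one on $Y$ has a smooth closed representative $\beta$ which vanishes near $\Sigma$, and whose coefficients in the flat coordinates of $Y$ have $W^{1,2}(Y)$-norm at most $K(Y)$. To see this, represent a basis by forms vanishing near $\Sigma$, and carry them to nearby surfaces by a smooth family of diffeomorphisms which are translations near the zeros.

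Take $Y=Y_t$. In the coordinates of $X$, the coefficients of $\beta$ have $W^{1,2}(Y_t)$-norm at most $2e^tK(Y_t)$. As $Q(f_v)=Q(a)+Q(b)$, pairing $v$ with such forms gives
$$\|v\|_{Y_t}^2\leq CK(Y_t)^2e^{2t}Q_{Y_t}(f_v)\qquad(v\in V).$$
Taking determinants,
$$\Phi(Y_t)\geq2\log\|v_1\wedge\dots\wedge v_k\|_{Y_t}-2kt-k\log\big(CK(Y_t)^2\big).$$
Almost surely $V$ is in general position to the Oseledets filtration at $e^{i\theta}X$. So the first term is $2t(\lambda_2+\dots+\lambda_{k+1})+o(t)$. The law of the last term does not depend on $t$, so it is $o(t)$ in probability. Finally $e^{-2t}\En_X\leq\En_{Y_t}\leq e^{2t}\En_X$, which by \eqref{Q} gives $e^{-t}Q_X\leq Q_{Y_t}\leq e^tQ_X$ and $|\Phi(Y_t)|\leq kt$. We can therefore take means:
$$\liminf_{t\to\infty}\frac1t\,\EE\,\Phi(Y_t)\geq-2\sum_{i=2}^{k+1}(1-\lambda_i)\geq-2k(1-\lambda_{k+1}).$$
Comparison with \eqref{green} proves the theorem.
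\end{proof}

\section{Voronoi cells}
We refer to \cite[\S4]{MS} for the Voronoi and Delaunay decompositions of $(X,\Sigma)$. The second has at most $3(2g-2+n)\leq12g$ edges. Let $\Theta$ be the set of unit directions at the zeros. It is a union of $n$ circles of total length $2\pi(2g-2+n)$. For $\theta\in\Theta$ let $\rho(\theta)$ be the distance along the ray $\theta$ to the boundary of the Voronoi cell. The polar coordinates $(\theta,t)$, $0<t<\rho(\theta)$, parametrize an open set of full measure, on which $r=t$.

The number $\rho(\theta)$ is the radius of the largest immersed disc, free of zeros, which passes through the given zero with inner normal $\theta$. In other words,
\begin{equation}\label{rho}
\rho(\theta)=\min_e\frac{|e|}{2\cos(\theta-\theta_e)},
\end{equation}
where $e$ runs over the oriented saddle connections whose initial direction $\theta_e\in\Theta$ satisfies $|\theta-\theta_e|<\pi/2$. The function $\rho$ is continuous, and the minimum is attained by a Delaunay edge.

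Cut $\Theta$ at the directions which are multiples of $\pi/4$. This gives at most $32g$ closed \emph{arcs} $J$. Put
$$\rho_J=\min_J\rho,\qquad x_J=\rho_J^{-1}\max_J\rho,\qquad\Omega_J=\{\theta\in J,\ t<\rho(\theta)\},$$
and $\Omega_J(s)=\Omega_J\cap\{t<s\}$. By \eqref{rho}, these are convex plane sets. The next two lemmas use only the invariance of $\mu$.

\begin{lemma}\label{arcs}
For $x\geq1$ we have $\EE\,\#\{J:x_J>x\}\leq Cg/\sqrt x$.
\end{lemma}
\begin{proof}
We may assume that $x$ is large. Put $e^{4t}=x/4$ and $\delta=e^{-2t}$. Let $S(X)$ be the set of $\theta\in\Theta$ with $\rho(\theta)>x\rho(\theta')$ for some $\theta'$ within $\pi/4$ of $\theta$. Let $S^+(X)$ be its $\pi/8$-neighbourhood. Then $\#\{J:x_J>x\}\leq C|S^+(X)|$. Let $Z(X)$ be the set of directions within $11\delta$ of $\theta_e\pm\pi/2$ for some oriented Delaunay edge $e$. Then $|Z(X)|\leq Cg\delta$.

We claim that an upward vertical direction $\theta_1\in S^+(X)$ lies in $Z(g_tX)$. Choose $\theta,\theta'$ as above with $|\theta-\theta_1|\leq\pi/8$, and put $\rho_0=\rho(\theta)$. Let $e$ realize $\rho(\theta')$, so that $|e|<2\rho_0/x$. The angle between $e$ and $\theta$ is at most $3\pi/4$, and by \eqref{rho} it is at least $\pi/4$. Thus $\theta_e$ is within $3\pi/8$ of one of the horizontal directions $\theta_1\pm\pi/2$.

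Let $\rho'$ be the function $\rho$ of $g_tX$, and let $\mathbf n$ be the unit vector of $\theta$. The image under $g_t$ of the disc $\{|v|^2<2\rho_0\langle v,\mathbf n\rangle\}$ contains the disc $\{e^{2t}|v|^2<2\rho_0\langle v,g_{-t}\mathbf n\rangle\}$. Hence some $\theta_2$ within $\delta$ of $\theta_1$ has
$$\rho'(\theta_2)\geq\rho_0e^{-t}\cos(\pi/8).$$
The saddle connection $g_te$ has length at most $e^t|e|$ and is within $3\delta$ of the horizontal. Let $\theta_3$ be at angle $5\delta$ from $\theta_1$, on the side of $e$. By \eqref{rho},
$$\rho'(\theta_3)\leq\frac{e^t|e|}{2\sin2\delta}\leq\frac{e^{3t}\rho_0}{x}=\frac{\rho_0e^{-t}}4 .$$
So $\log\rho'$ varies by more than $1$ between $\theta_2$ and $\theta_3$, and its derivative exceeds $1/(6\delta)$ in absolute value at some intermediate $\theta_4$. That derivative is $\tan(\theta_4-\theta_{e'})$ for a Delaunay edge $e'$ of $g_tX$. Therefore $\theta_4$ is within $6\delta$ of $\theta_{e'}\pm\pi/2$, which proves the claim.

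By rotation invariance, $\EE|S^+|$ is $2\pi$ times the mean number of upward vertical directions in $S^+$, and the same holds for $Z$. The claim and the $g_t$-invariance of $\mu$ give $\EE|S^+|\leq\EE|Z|\leq Cg\delta$.
\end{proof}

Cylinders are always maximal, and the modulus is the height divided by the circumference. Let $\cyl(x)$ be the number of cylinders of modulus at least $x$.

\begin{lemma}\label{cylinders}
We have $\EE\,\cyl(x)\leq Cg/x$. The mean number of cylinders of height at least $h$ is at most $C/h^2$.
\end{lemma}
\begin{proof}
The middle thirds of distinct cylinders of modulus at least $10$ are disjoint. Indeed, the shorter of the two closed geodesics through a common point would stay inside the other cylinder. So there are at most $3g-3+n$ such cylinders, and their total area is at most $3$.

To an oriented cylinder attach its area $a$ and the vector $v=\mathrm{hol}/\sqrt a$, where $\mathrm{hol}$ is the holonomy of its core. The modulus is $|v|^{-2}$. For $a$ in a given Borel set, the mean counting measure of $v$ is $SL_2(\R)$-invariant on $\R^2\setminus\{0\}$ and finite on a punctured disc. It is therefore a multiple of Lebesgue measure. So there is a measure $\sigma$ on $(0,1]$ such that the pairs (area, modulus) have intensity $\sigma(da)\,dm/m^2$. The first paragraph gives $\int d\sigma\leq Cg$ and $\int a\,d\sigma\leq30$. Both statements follow, since the height is $\sqrt{am}$.
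\end{proof}

For $y\notin\Sigma$, the exponential map $\exp_y$ is a local translation on the Euclidean disc of radius $r(y)$. Let $B_y$ be the image of the concentric disc of radius $r(y)/4$. If $\exp_y$ is injective on this smaller disc, put $\nu(y)=1$.

\begin{lemma}\label{mult}
Otherwise $y$ lies in a cylinder of circumference $\ell\leq r(y)/2$, at distance between $r(y)/2$ and $r(y)$ from its boundary. Put $\nu(y)=r(y)/\ell$. The cylinder has modulus at least $\nu(y)$, and $\exp_y$ is at most $\nu(y)$-to-one on the smaller disc.
\end{lemma}
\begin{proof}
Suppose that two points of the smaller disc differ by $v$ and have the same image. Then $|v|\leq r(y)/2$, and $\exp_y(z+v)=\exp_y(z)$ on the whole convex set where both sides are defined. So every line parallel to $v$ within $r(y)/2$ of the centre projects into a closed geodesic of length at most $|v|$. These geodesics lie in one cylinder. The distance from $y$ to its boundary is at most $r(y)$ because its interior contains no zero. On the smaller disc, $\exp_y$ is a restriction of the universal covering of the cylinder. Its multiplicity is thus at most $1+r(y)/(2\ell)\leq\nu(y)$.
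\end{proof}

If $r(y)\geq4$, the smaller disc has area greater than $1$ and cannot embed. By Lemmas \ref{cylinders} and \ref{mult} there is an absolute constant $h_0$ such that
\begin{equation}\label{radius}
\mu\{\max r<h_0\}\geq3/4 .
\end{equation}

For $u\in W$ let $u_y$ be the mean of $u\circ\exp_y$ on the disc of radius $r(y)/16$. The Poincar\'e inequality on the disc of radius $r(y)/4$ gives
\begin{equation}\label{local}
|u_y-u_{y'}|^2\leq C\nu(y)\En(u;B_y)\qquad\text{if }\mathrm{dist}(y,y')\leq r(y)/10 .
\end{equation}
Let $X^\circ=\bigcup_J\overline{\Omega_J}\cap\{r\geq\rho_J/2\}$. This is the complement of disjoint star-shaped neighbourhoods of the zeros, so it is compact and connected. Choose a maximal subset $\mathcal V\subset X^\circ$ whose distinct points satisfy $\mathrm{dist}(y,y')\geq\min(r(y),r(y'))/100$. Join $y,y'\in\mathcal V$ by an edge if the open balls of radii $r(y)/100$ and $r(y')/100$ about them meet. Then \eqref{local} applies to every edge.

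\begin{lemma}\label{graph}
The graph $\mathcal V$ is connected. Its degrees and the overlap of the sets $B_y$, $y\in\mathcal V$, are at most $C$. Moreover
$$\#\mathcal V\leq C\sum_J(1+\log x_J),\qquad\#\{y\in\mathcal V:2^j\leq\nu(y)<2^{j+1}\}\leq C\,\cyl(2^j)\quad(j\geq1).$$
\end{lemma}
\begin{proof}
By maximality the balls cover $X^\circ$, so the graph is connected. The vertices within $r(y_0)/2$ of a point $y_0$ lift under $\exp_{y_0}$ to an $r(y_0)/200$-separated subset of a disc of radius $r(y_0)/2$. This bounds the degrees and the overlap.

For the same reason, each set $\overline{\Omega_J}\cap\{s\leq r\leq2s\}$ contains at most $C$ vertices. This gives the first count. A vertex with $2^j\leq\nu(y)<2^{j+1}$ lies in a cylinder of modulus at least $2^j$, within $2^{j+1}\ell$ of its boundary. Two such vertices belonging to the same cylinder are at least $2^j\ell/100$ apart. So each cylinder has at most $C$ of them.
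\end{proof}

\section{Upper bounds}
Fix an integer $M\geq3$. Call an arc \emph{good} if $x_J\leq M^4$, and \emph{bad} otherwise. By Lemma \ref{arcs},
\begin{equation}\label{bad}
\EE\sum_J(1+\log x_J)\leq Cg,\qquad\EE\sum_{J\text{ bad}}(1+\log x_J)\leq Cg/M .
\end{equation}
We write $|A|$ for the area of a set $A$ and $u_A$ for the mean of $u$ on it. Let $u_J$ be the mean of $u$ on the circular sector $\Omega_J(\rho_J)$.

\begin{definition}
A grouping of resistance $R\geq\log M$ is a partition of the good arcs into pieces $P$ of at most $CM$ arcs each, together with quadratic forms $\En_P$ on $W$, such that
$$\sum_{J\in P}\En(u;\Omega_J)\leq\En_P(u),\qquad\sum_P\En_P(u)\leq C\En(u),$$
and $|u_J-u_{J'}|^2\leq R\,\En_P(u)$ for all $J,J'\in P$.
\end{definition}

\begin{lemma}\label{hardy}
Suppose that $\max r<h_0$ and that $X$ has a grouping of resistance $R$ with $p$ pieces. Put
$$\kappa=\max(p-1,0)+\sum_{J\text{ bad}}(1+\log x_J).$$
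Then $X$ has property $H(C\kappa,CMR)$.
\end{lemma}
\begin{proof}
Put $s'=s\sqrt{2/\varepsilon}$. If $\rho_J\geq s'$, then $\Omega_J(s')$ is a circular sector, and its Poincar\'e inequality gives
$$\int_{\Omega_J(s)}|u|^2\leq\varepsilon\int_{\Omega_J}|u|^2+Cs'^2\En(u;\Omega_J).$$
Renaming $s'$ as $s$, it remains to find $\Pi$ such that, for all $s>0$ and $u\in W\cap L_0^2$,
\begin{equation}\label{goal}
\sum_{\rho_J\leq s}\int_{\Omega_J(s)}|u|^2\leq4\|\Pi u\|^2+CMRs^2\En(u).
\end{equation}
We shall list finitely many sets, called anchors, and let $\Pi$ project onto the span of their indicator functions. For a given $s$ we use at most one anchor for each bad arc and each piece. These anchors $A$ have disjoint interiors, so $\sum|A||u_A|^2\leq\|\Pi u\|^2$.

The anchors of a bad arc are the sets $\Omega_J(2^i\rho_J)$ with $0\leq i\leq1+\log_2x_J$. For $s\geq\rho_J$, the smallest anchor $A$ containing $\Omega_J(s)$ is convex and has diameter at most $2s$. The Poincar\'e constant of a convex plane set is at most $(\mathrm{diam}/\pi)^2$ by \cite{PW}. Hence
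$$\int_{\Omega_J(s)}|u|^2\leq|A||u_A|^2+Cs^2\En(u;\Omega_J).$$

Now let $J$ be good and $s\geq\rho_J$. On $\Omega_J(\rho_J)$ the integral of $|u-u_J|^2$ is at most $C\rho_J^2\En(u;\Omega_J)$. For $\rho_J/2\leq t_0\leq\rho_J\leq t<\rho(\theta)$ we have
$$|u(\theta,t)-u(\theta,t_0)|^2\leq\log(2x_J)\int_0^{\rho(\theta)}|\nabla u(\theta,t')|^2\,t'\,dt' .$$
Averaging over $t_0$ and integrating, we get $\int_{\Omega_J(s)}|u-u_J|^2\leq Cs^2\log M\,\En(u;\Omega_J)$.

For a piece $P$ let $U_P(s)$ be the union of the $\Omega_J(s)$ with $J\in P$ and $\rho_J\leq s$. Let $u_P=u_J$ for one chosen $J\in P$. Then $|U_P(s)|\leq CMs^2$ and
\begin{equation}\label{piece}
\int_{U_P(s)}|u-u_P|^2\leq C\big(R\,|U_P(s)|+s^2\log M\big)\En_P(u).
\end{equation}
Let $U=U_P(s)$ be contained in $A=U_P(s_*)$. Applying \eqref{piece} to both sets gives
\begin{align}
\int_U|u|^2&\leq2\int_U|u-u_P|^2+4|U||u_A|^2+4\frac{|U|}{|A|}\int_A|u-u_P|^2\notag\\
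&\leq4|A||u_A|^2+C\Big(MRs^2+\frac{|U|}{|A|}s_*^2\log M\Big)\En_P(u).\label{anchor}
\end{align}
So it is enough to choose $A$ with $s_*^2|U|/|A|\leq CMs^2$.

Put $s_j=M^{j/2}\max_{J\in P}\rho_J$, and take the sets $U_P(s_j)$, $0\leq j\leq8$, as anchors. Since the arcs are good, $U_P(s_8)$ is the union of all $\Omega_J$ with $J\in P$. If $s\leq s_0$, take $s_*=s_0$ and use $|A|\geq cs_0^2$. If $s_{j-1}<s\leq s_j$, take $s_*=s_j$, so that $s_*^2\leq Ms^2$. If $s>s_8$, take $s_*=s_8$. Summing over the pieces and the bad arcs proves \eqref{goal}. If $\kappa\neq0$, then $\kappa\geq1$ and there are at most $C\kappa$ anchors.

If $\kappa=0$, all arcs belong to a single piece. In this case we use \eqref{anchor} with $s_*=h_0$. Then $A$ has full measure, so $|A|=1$ and $u_A=0$. Thus \eqref{goal} holds with $\Pi=0$.
\end{proof}

\begin{lemma}\label{groupings}
There is a measurable function $\kappa_1\geq0$ with $\EE\,\kappa_1\leq Cg/M$ such that every $X$ has
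\begin{enumerate}
\item a grouping of resistance $CM\log M$ with at most $1+\kappa_1(X)$ pieces;
\item a grouping of resistance $C\log^2M$ with at most $n+\kappa_1(X)$ pieces.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $y_J\in X^\circ$ be the point at distance $\rho_J/2$ on the middle ray of $J$. Attach $J$ to a vertex $y\in\mathcal V$ with $\mathrm{dist}(y,y_J)<r(y)/100$. The disc of radius $r(y_J)/16$ about $y_J$ is embedded in $\Omega_J(\rho_J)$ and lies in $B_y$. These discs are disjoint, so by area at most $C$ arcs are attached to each vertex. By the Poincar\'e inequality on the sector and \eqref{local},
\begin{equation}\label{attach}
|u_J-u_y|^2\leq C\En(u;\Omega_J)+C\nu(y)\En(u;B_y).
\end{equation}

Delete the vertices with $\nu(y)>M$, and let $d$ be their number. The remaining graph has at most $1+Cd$ components. Give each remaining vertex the weight $1+\nu(y)/\log M\leq2M$, and let $b$ be the total weight. In a rooted spanning tree of each component, repeatedly cut off a minimal descendant subtree of weight at least $M$. Since the degrees are bounded, this divides the graph into at most $1+Cd+b/M$ connected parts, each of weight at most $CM$.

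The good arcs attached to one part form a piece $P$. Let $\En_P$ be the sum of $\En(u;B_y)$ over the part and of $\En(u;\Omega_J)$ over $J\in P$. A part has at most $CM$ vertices, and $\sum\nu(y)\leq CM\log M$ on it. Apply \eqref{local}, \eqref{attach} and the Cauchy--Schwarz inequality along a simple path in the part. This gives $|u_J-u_{J'}|^2\leq CM\log M\,\En_P(u)$. Each good arc attached to a deleted vertex is made a piece by itself, with $\En_P=\En(\,\cdot\,;\Omega_J)$. The bounded overlap gives $\sum\En_P\leq C\En$.

There are at most $1+Cd+b/M$ pieces in all. By Lemma \ref{graph},
$$d\leq C\sum_{2^{j+1}>M}\cyl(2^j),\qquad b\leq C\sum_J(1+\log x_J)+\frac C{\log M}\sum_{2\leq2^j\leq M}2^j\cyl(2^j).$$
By Lemma \ref{cylinders} and \eqref{bad}, the right sides have means at most $Cg/M$ and $Cg$.

(2) Remove the bad arcs and cut the rest of $\Theta$ into intervals $P$ of at most $M$ consecutive arcs. This can be done with at most $n+\#\{J\text{ bad}\}+32g/M$ intervals, which is as required by \eqref{bad}. Put $\En_P=\sum_{J\in P}\En(\,\cdot\,;\Omega_J)$. In the conformal coordinates $(\theta,\log t)$, this is the energy on the region of $P\times\R$ below the graph of $\log\rho$. In the rest of the proof, means on rectangles are taken in these coordinates.

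On each arc of $P$ the oscillation of $\log\rho$ is at most $L=4\log M$. Let $i_0\geq0$ be minimal such that $P$ has at most $2^{i_0}$ arcs. For $J\in P$ and $0\leq i\leq i_0$, let $I_i$ be the union of the arcs of $P$ fewer than $2^i$ steps from $J$. Its length is comparable to $2^i$. The rectangles
$$S_i=I_i\times\big(\log\rho_J-2^{i+2}L,\ \log\rho_J-(2^i-1)L\big)$$
lie below the graph, have aspect ratio at most $CL$, and have bounded overlap. Consecutive ones share a definite fraction of their areas. So by the Poincar\'e inequality their means differ by at most $C(L\,\En(u;S_i\cup S_{i+1}))^{1/2}$. Hence the means on $S_0$ and $S_{i_0}$ differ by at most $C(Li_0\,\En_P)^{1/2}$.

Both $u_J$ and the mean on $S_0$ are within $C(L\En_P)^{1/2}$ of the mean on $J\times(\log\rho_J-1,\log\rho_J)$. For another arc $J'\in P$ we have $|\log\rho_J-\log\rho_{J'}|\leq2^{i_0}L$. So the last rectangles for $J$ and $J'$ lie in a common rectangle below the graph, of comparable size, and their means differ by at most $C(L\En_P)^{1/2}$. Altogether $|u_J-u_{J'}|^2\leq C\log^2M\,\En_P(u)$.
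\end{proof}

\begin{theorem}\label{main}
There is an absolute constant $c>0$ such that every invariant measure on $\Omega\mathcal{M}_g(m_1,\dots,m_n)$ satisfies, for $1\leq k\leq g-1$,
$$1-\lambda_{k+1}\geq c\,\frac{(k/g)^4}{\log^2(2g/k)},\qquad\text{and}\qquad1-\lambda_{k+1}\geq c\,\frac{(k/g)^2}{\log^4(2g/k)}\quad\text{if }n-1\leq ck .$$
\end{theorem}
\begin{proof}
Use the first grouping of Lemma \ref{groupings}. By \eqref{radius}, \eqref{bad} and Markov's inequality, there is a set of measure at least $1/2$ on which $\max r<h_0$ and $\kappa\leq Cg/M$. By Lemma \ref{hardy}, property $H(C_3g/M,\,CM^2\log M)$ holds on this set, with $C_3$ absolute. Take $M=3+\lceil C_3g/(c_1k)\rceil$. Theorem \ref{criterion} gives $1-\lambda_{k+1}\geq cM^{-4}\log^{-2}M$, which is the first bound.

In the same way, the second grouping gives $H\big(C_4(n-1+g/M),\,CM\log^2M\big)$ on a set of measure at least $1/2$. If $n-1\leq c_1k/(2C_4)$, take $M=3+\lceil2C_4g/(c_1k)\rceil$. Then $1-\lambda_{k+1}\geq cM^{-2}\log^{-4}M$.
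\end{proof}

\section{Applications}
\paragraph{\textbf{Large genus limits}}
The first consequence controls the distribution of the spectrum near $1$, for all orbit closures at once.

\begin{corollary}\label{count}
For every invariant measure in genus $g$ and $0<\delta\leq1/2$,
$$\#\{2\leq i\leq g:\lambda_i\geq1-\delta\}\leq Cg\,\delta^{1/4}\log^{1/2}(1/\delta).$$
In particular, along any sequence of invariant measures with $g\to\infty$, no weak limit of the empirical measures of $\lambda_1,\dots,\lambda_g$ has an atom at $1$.
\end{corollary}
\begin{proof}
Let $k$ be the left side. We may assume $k/g\geq\delta^{1/4}$, so that $\log(2g/k)\leq C\log(1/\delta)$. Since $1-\lambda_{k+1}\leq\delta$, Theorem \ref{main} gives $(k/g)^4\leq C\delta\log^2(1/\delta)$.
\end{proof}

\paragraph{\textbf{Hyperelliptic components}}
On $\Omega\mathcal{M}^{hyp}_g(2g-2)$ the normalized slopes are $w_i=1-\frac{2(i-1)}{2g-1}$, and on $\Omega\mathcal{M}^{hyp}_g(g-1,g-1)$ they are $w_i=1-\frac{i-1}g$ \cite{YZ13}. By \cite{EKMZ}, the exponents of these components satisfy $\sum_{i\leq j}\lambda_i\geq\sum_{i\leq j}w_i$ for all $j\leq g$.

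\begin{corollary}\label{hyp}
On either hyperelliptic component, for $1\leq k\leq g-1$,
$$c\,\frac{(k/g)^4}{\log^2(2g/k)}\leq1-\lambda_{k+1}\leq\frac{2k}g .$$
Hence $\lambda_{k(g)}\to1$ if and only if $k(g)/g\to0$.
\end{corollary}
\begin{proof}
The lower bound is Theorem \ref{main}. The upper bound is trivial if $2k>g$. Otherwise
$$k(1-\lambda_{k+1})\leq\sum_{i\leq2k}(1-w_i)\leq\frac{2k(2k-1)}{2g-1}\leq\frac{2k^2}g .\qedhere$$
\end{proof}

\paragraph{\textbf{Individual surfaces}}
Chaika and Eskin \cite{CE} proved that, on every translation surface, almost every direction is Oseledets generic for the affine measure on its orbit closure. So the bounds of Theorem \ref{main} hold in almost every direction on every translation surface of genus $g$, including unfoldings of rational polygons.

\medskip
\paragraph{\textbf{Cyclic covers}}
We end with the examples announced in the introduction.

\begin{theorem}\label{example}
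For every odd $g\geq3$ there is a Teichm\"uller curve in $\Omega\mathcal{M}_g(1^{2g-2})$ with $1-\lambda_{k+1}\leq C(k/g)^2$ for all $1\leq k\leq g-1$.
\end{theorem}
\begin{proof}
Let $Y$ be the origami of genus three with eight squares known as the Eierlegende Wollmilchsau. Its four vertices are simple zeros, and its Veech group is $SL_2(\Z)$ \cite{HS}. By \cite{MY} there is a splitting $H_1(Y,\Sigma;\mathbb Q)=H^{st}\oplus H'$ with $H^{st}\subset H_1(Y;\mathbb Q)$, invariant under the affine group. This group acts on $H^{st}\cong\mathbb Q^2$ by the derivative, and on $H'$ through a finite group. Let $\Gamma$ be a torsion-free subgroup of finite index which fixes the zeros and acts trivially on $H'$. We identify it with its image in $SL_2(\Z)$.

Choose a primitive class $\alpha\in H^1(Y,\Z)$ which vanishes on $H^{st}$. It is fixed by $\Gamma$. Let $\widetilde Y$ be the associated $\Z$-cover and $Y_d$ its quotient of degree $d$. Then $Y_d$ is an origami of genus $g=2d+1$ with simple zeros. Lift $\Gamma$ to $\widetilde Y$ so as to fix one chosen zero.

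Let $z$ be the deck transformation. The $\R[z^{\pm1}]$-module $\mathsf H=H_1(\widetilde Y,\widetilde\Sigma;\R)$ is presented by $16$ edges and $8$ squares. So it has rank at least $8$, and $\mathsf H/(z^d-1)=H_1(Y_d,\Sigma_d;\R)$. The action of $\Gamma$ on the free module $\mathsf H/\text{torsion}$ is given by matrices $\pi_z(\gamma)$ of real Laurent polynomials. The representation $\pi_1$ is the quotient of the $9$-dimensional space $H_1(Y,\Sigma;\R)$ by an invariant subspace of dimension at most one. It is therefore the sum of $H^{st}$ and a trivial representation. We choose a Euclidean norm for which this sum is orthogonal.

Suppose that $\gamma\in\Gamma$ is a product of Dehn twists in parallel core curves $\gamma_i$, with multiplicities $n_i$ of the same sign. Pairing $\gamma^*\alpha-\alpha=0$ with $\alpha$ gives $\sum n_i\alpha(\gamma_i)^2=0$. So the cores lift to closed curves, and the lift of $\gamma$ is again a multitwist. Consequently $\pi_z(\gamma^a)=1+a(\pi_z(\gamma)-1)$.

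We now use the continued fraction coding of the geodesic flow, as in \cite{MMY}. Let $a_1,a_2,\dots$ be the digits of a typical direction. Put $\Gamma_l=U_l^{a_l}\cdots U_1^{a_1}$, where the $U_l$ alternate between $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$. Write $\Gamma_l=h_l\gamma_l$, with $\gamma_l\in\Gamma$ and $h_l$ in a fixed finite set of coset representatives. Up to bounded factors, the cocycle at time $t_l=\log\|\Gamma_l\|\geq cl$ is the action of $\gamma_l$. We claim that, for $|\theta|$ below an absolute constant,
\begin{equation}\label{twisted}
\|\pi_{e^{i\theta}}(\gamma_l)\|\geq c\,e^{t_l}e^{-C\theta^2l}
\end{equation}
whenever $l$ is a multiple of a fixed integer $l_0$.

The element $\gamma_l\gamma_{l-1}^{-1}=h_l^{-1}U_l^{a_l}h_{l-1}$ has the form $\gamma'\gamma^a$, where $0\leq a\leq a_l$, the elements $\gamma',\gamma$ belong to a fixed finite subset of $\Gamma$, and $\gamma$ is a multitwist. Hence
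$$\pi_{e^{i\theta}}(\gamma_l\gamma_{l-1}^{-1})=A_l+i\theta A_l'+O(a_l\theta^2),$$
with real matrices $A_l,A'_l$ of norm $O(a_l)$. Put $v_l=\gamma_l(1,1)\in H^{st}$ and $e_l=v_l/|v_l|$. Then $|v_l|\asymp e^{t_l}$ and $|v_l|/|v_{l-1}|\asymp a_l$. There is also an absolute $l_0$ with $|v_{l+l_0}|\geq2|v_l|$ for all $l$.

Multiply a block of $l_0$ consecutive steps by $|v_l|/|v_{l+l_0}|$. In the splittings $\R e_l\oplus e_l^\perp$ and $\R e_{l+l_0}\oplus e_{l+l_0}^\perp$, it becomes
$$\begin{pmatrix}1&*\\0&K\end{pmatrix}+i\theta A'+O(\theta^2),\qquad\|K\|\leq\tfrac12,$$
where the two displayed matrices are real and all bounds are absolute. The bound on $K$ holds because $\pi_1$ has determinant one on $H^{st}$ and is trivial on its complement.

Apply this matrix to $e_l+\xi$, where $\xi\in e_l^\perp\otimes\mathbb C$ satisfies $|\mathrm{Im}\,\xi|\leq C_5|\theta|$ and $|\mathrm{Re}\,\xi|\leq C_6\theta^2$. The result is $\vartheta(e_{l+l_0}+\xi')$, with $\mathrm{Re}\,\vartheta=1+O(\theta^2)$ and $\mathrm{Im}\,\vartheta=O(\theta)$. For $\theta$ small in terms of $C_5$ and $C_6$,
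$$|\mathrm{Im}\,\xi'|\leq(C_5/2+C)|\theta|,\qquad|\mathrm{Re}\,\xi'|\leq\big(C_6/2+C(1+C_5)^2\big)\theta^2 .$$
Choose first $C_5$ and then $C_6$ large, so that $\xi'$ satisfies the same bounds as $\xi$. Induction from $\xi=0$ proves \eqref{twisted}.

The space $H_1(Y_d,\Sigma_d;\mathbb C)$ is the sum of the eigenspaces of $z$, and the $j$-th one has $\pi_{e^{2\pi ij/d}}$ as a quotient. If $k\leq cd$, then by \eqref{twisted} the eigenspaces $j=0,\dots,k$ supply $k+1$ exponents which are at least $1-C(k/d)^2>0$. These are exponents of absolute homology, because $\Gamma$ acts on the relative quotient through a finite group. For $k>cd$ the statement follows from $\lambda_{k+1}\geq0$.
\end{proof}

\end{document}
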